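# Invariant Gibbs measures and critical well-posedness for the Calogero–Sutherland derivative NLS equation at every depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Calogero–Sutherland derivative nonlinear Schrödinger equation on the circle, together with its finite depth version, the intermediate NLS equation. First, we prove that after removal of a conserved, possibly infinite, phase velocity, the flow extends continuously and globally to the critical space $L^2(\mathbb T)$. No Hardy condition is imposed. The data are arbitrary in the defocusing case, and of mass less than $1$ in the focusing case. Second, in the same range of masses, we construct the Gibbs measures and prove their invariance, on the full space at every depth and on the Hardy space at infinite depth. On the full space, the phase renormalization is almost surely necessary.

## 1. Introduction

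Traveling waves and finite gap potentials describe special motions of a nonlinear dispersive equation. Typical motions at thermal equilibrium are described by its Gibbs measure. In dimension one, this measure lives on functions that just fail to be in $H^{1/2}$. When the nonlinearity contains a derivative, even the existence of the dynamics at this regularity is a serious issue.

This paper deals with the equation
$$
i\partial_tu+\partial_x^2u=\sigma\,u\,(D+\mathcal T)(|u|^2),\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z. \tag{INLS}
$$
Here $D=-i\partial_x$, and $\mathcal T$ is the Fourier multiplier with symbol $n\coth(\delta n)$ for $n\ne0$ and $0$ for $n=0$. The parameter $\delta\in(0,\infty]$ is the depth. The sign $\sigma=1$ is defocusing and $\sigma=-1$ is focusing.

For $\delta=\infty$ we have $D+\mathcal T=2D\Pi$, where $\Pi$ is the Szegő projector onto the Hardy space $L^2_+$ of functions with nonnegative frequencies. Then (INLS) is the Calogero–Sutherland DNLS equation, whose traveling waves and finite gap potentials in $L^2_+$ were studied by Badreddine [Ba25].

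Chapouto, Forlano and Laurens [CFL26a] left open the construction of the Gibbs dynamics for (INLS), as well as the Cauchy problem in $H^s(\mathbb T)$ for $0\le s<\frac12$. We solve both problems. The solution at time $t$ is first characterized spectrally, through a gluing problem for a family of Lax operators. This characterization is stable in $L^2$. It then lets us approximate (INLS) by ordinary differential equations which preserve the Gibbs measure.

### 1.1. Main results

**Settings and notation.** Integrals over $\mathbb T$ are taken with respect to $dx/2\pi$. We write $\langle f|g\rangle=\int f\bar g$, $\|f\|=\|f\|_{L^2}$, $\langle n\rangle=1+|n|$, $e_j=e^{ijx}$ and $f\otimes g=\langle\cdot|g\rangle f$. The shift $Sf=e_1f$ is unitary on $L^2=L^2(\mathbb T)$. With $\rho=|u|^2$, the mass and the energy are
$$
M(u)=\int\rho,\qquad E(u)=\|Du\|^2+\frac\sigma2\langle D(u^2)|u^2\rangle+\frac\sigma2\langle\mathcal T\rho|\rho\rangle+\frac13\int\rho^3 .
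$$
We denote by $\theta=\theta_u$ the mean-zero primitive of $\rho-M$. Functions in $H^4(\mathbb T)$ are called *regular*. The phase space is
$$
\mathcal X=L^2\quad(\sigma=1),\qquad \mathcal X=\{u\in L^2:M(u)<1\}\quad(\sigma=-1).
$$
Our basic Lax operator acts on the whole of $L^2$:
$$
L_u=D+\sigma\,uF(D)\bar u,\qquad F(n)=\frac1{1+e^{-\delta(2n+1)}} .
$$
For $\delta=\infty$, $F(D)=\Pi$. The eigenvalues $\lambda_j(u)$, $j\in\mathbb Z$, are labeled increasingly so that $\lambda_j-j\to0$ as $j\to-\infty$. For regular $u$ we set
$$
\Omega(u)=2\sum_{j<0}(\lambda_j(u)-j).
$$

We begin with the dynamics.

**Theorem 1.1 (The flow at critical regularity).** *Let $0<\delta\le\infty$ and $\sigma=\pm1$.*

1. *For regular $u_0\in\mathcal X$, the solution $u(t)$ of (INLS) is global, and $\Omega$ is finite and conserved.*
2. *The map $\Phi_t(u_0)=e^{it\Omega(u_0)}u(t)$ extends uniquely to a jointly continuous flow $\Phi:\mathbb R\times\mathcal X\to\mathcal X$. Its orbits are relatively compact.*
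3. *Suppose that $u_0\in\mathcal X$ satisfies*
$$
\sum_{n<0}|n|\,|\widehat u_0(n)|^2=\infty. \tag{1.1}
$$
*If regular data converge to $u_0$ in $L^2$, then the corresponding solutions of (INLS) converge to $0$ in $\mathcal D'(\mathbb R\times\mathbb T)$.*

In particular, without the phase factor, the solution map has no continuous extension to $H^s(\mathbb T)\cap\mathcal X$ for $0\le s<\frac12$.

We turn to the Gibbs measures. There are two settings, each with a set of frequencies $I$, a coordinate $w$ and a constant $q$.

* **(F) Full space:** $0<\delta\le\infty$, $I=\mathbb Z$, $w=\mathcal G(u):=e^{i\sigma\theta_u/2}u$, and $q=1$.
* **(H) Hardy space:** $\delta=\infty$, $I=\mathbb Z_{\ge0}$, $w=u$, and $q=3$.

The gauge $\mathcal G$ is a smooth diffeomorphism of $L^2$. It puts (INLS) in canonical Hamiltonian form, up to translations and phase rotations (Section 4.1). In both settings we write $\mathcal E(w)=E(u)$.

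Fix $\beta>0$. Let $W$ be the law of $\sum_{n\in I}\gamma_ne_n/\sqrt{\beta(1+n^2)}$, where the $\gamma_n$ are independent standard complex Gaussians. Let $w_N=\pi_Nw$ be the projection onto the frequencies $|n|\le N$, and set
$$
c_N=\sum_{n\in I,\,|n|\le N}\frac{|n|}{\beta(1+n^2)},\qquad
R_N(w)=\mathcal E(w_N)-\|Dw_N\|^2-q\sigma c_NM(w_N),
$$
$$
\varrho_N(w)=\mathbf 1_{\{M(w_N)\le M_0\}}\,e^{-\beta R_N(w)} .
$$

**Theorem 1.2 (Invariance of the Gibbs measures).** *Consider either setting. Let $M_0\in(0,\infty)$ if $\sigma=1$, and $M_0\in(0,1)$ if $\sigma=-1$.*

1. *$R_N$ converges in $W$-probability to a finite limit $R$, and $\varrho_N$ converges in $L^1(W)$ to $\varrho=\mathbf 1_{\{M\le M_0\}}e^{-\beta R}$.*
2. *Let $\mu$ be the law of $u$ when $w$ has the probability law proportional to $\varrho\,dW$. Then $(\Phi_t)_*\mu=\mu$ for all $t\in\mathbb R$.*
3. *In setting (F), $\mu$-almost every datum satisfies (1.1). In setting (H), $\Omega$ vanishes, so $\Phi_t$ is the flow of the equation itself.*

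**Remark 1.1.** By Poincaré's theorem, $\mu$-almost every orbit is recurrent in $L^2$. Since $M$ is conserved, the density may also be multiplied by any bounded nonnegative function of the mass.

**Remark 1.2.** For $\delta=\infty$, the number $1$ in the definition of $\mathcal X$ cannot be increased: Chen and Lenzmann [CL26] constructed smooth blow-up solutions of every mass in $(1,2)$.

### 1.2. About the equation

Equation (INLS) was derived by Pelinovsky [Pe95] for internal waves. Its focusing, infinite depth version is a continuum limit of the Calogero–Sutherland system [ABW09].

*1.2.1. Well-posedness.* For $\delta=\infty$, global well-posedness in $L^2_+$, below the soliton mass in the focusing case, is due to Badreddine [Ba24] on $\mathbb T$ and to Killip–Laurens–Vişan [KLV25] on $\mathbb R$. See also [GL24, KMaV26]. The proofs in [Ba24, KLV25] use an explicit formula of Gérard's type [Ge23], which is tied to the Hardy space.

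On the full space over $\mathbb T$, [CFL26a] gives local well-posedness for $s\ge\frac12$. It gives global well-posedness in $H^1$ in the defocusing case, and for small mass when $\frac12\le s\le1$. For the line, see [CFL26b, Ha26].

The only result on the Cauchy problem that we use is [CFL26a, Theorem 1.1] with $s=4$: *for $0<\delta\le\infty$ and $u_0\in H^4$, (INLS) has a unique solution in $C([-T,T];H^4)$, with $T$ depending only on $\delta$ and $\|u_0\|_{H^4}$.*

*1.2.2. Integrability.* Badreddine [Ba26] constructed Birkhoff coordinates on $L^2_+(\mathbb T)$ for $\delta=\infty$, $\sigma=1$. At finite depth, Lax pairs are known on the line [PG95, CFL25], but their direct transcription to the circle fails because of the zero mode [CFL26a]. We insert a complex Bloch parameter. It plays the role of Krichever's spectral parameter for the elliptic Calogero–Moser system [Kr80]. Our commutation rules with $S$ extend those of [GK21, Ba24].

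*1.2.3. Invariant measures.* The subject goes back to Lebowitz–Rose–Speer [LRS88] and Bourgain [Bo94]. The closest results concern the derivative NLS [NORS12] and Benjamin–Ono [De15] equations.

We borrow three ideas. The first is approximation by commuting flows [KV19], used for invariant measures in [KMuV20] and for the Hardy space equation in [KMaV26]. The second is to estimate the defect of invariance of a truncated flow at a fixed time [TV14]. The third is to obtain exponential integrability from Gaussian isoperimetry [FO10].

### 1.3. Outline of the paper

Section 2 shows that the spectrum of $L_u$ controls compactness in $L^2$. Section 3 proves Theorem 1.1. The approximating flows are built in Section 4. The Gibbs measures are constructed in Section 5, and their invariance is proved in Section 6. Section 7 lists open problems.

## 2. Spectral analysis of the Lax operators

For $u\in L^2$ and a bounded sequence $k$, let
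$$
L[u,k]f=Df+u\,k(D)(\bar uf).
$$
The domain consists of the absolutely continuous $f$ for which this expression is in $L^2$. Thus $L_u=L[u,\sigma F]$. We also write
$$
k\star Q=\sum_nk(n)S^nQS^{-n},\qquad\text{so that}\qquad k\star(f\otimes g)=f\,k(D)\,\bar g .
$$
The following facts are immediate, for $c\in\mathbb R$:
$$
S^{-1}L[u,k]S=L[u,k(\cdot+1)]+1,\qquad e^{ic\theta}L[u,k]e^{-ic\theta}=L[e^{ic\theta}u,k-c]+cM, \tag{2.1}
$$
$$
\|L[u,k]-L[u,k']\|\le M\|k-k'\|_{\ell^1}. \tag{2.2}
$$

**Lemma 2.1.** *The adjoint of $L[u,k]$ is $L[u,\bar k]$. The resolvent is Hilbert–Schmidt and bounded from $L^2$ to $L^\infty$. It is real analytic in $(u,k)\in L^2\times\ell^\infty$ for both norms. If $u_n\to u$ in $L^2$ and $k_n\to k$ pointwise and boundedly, then $L[u_n,k_n]\to L[u,k]$ in the norm resolvent sense.*

*Proof.* The operator $G=(D-\lambda)^{-1}$ is convolution with $2\pi ie^{i\lambda x}/(1-e^{2\pi i\lambda})$, $0<x<2\pi$. This kernel is uniformly bounded for $|\operatorname{Im}\lambda|\ge1$, and tends pointwise to $0$ as $|\operatorname{Im}\lambda|\to\infty$. Hence $Gu$, $\bar uG$ and $T=\bar uGu$ are Hilbert–Schmidt, and $\|T\|\to0$. Solving first for $\bar uf$, we find for large $|\operatorname{Im}\lambda|$ that
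$$
(L[u,k]-\lambda)^{-1}=G-Gu\,k(D)\,(1+Tk(D))^{-1}\bar uG .
$$
The assertions follow from this formula and the resolvent identity. For the last one, note that $k_n(D)$ and its adjoint converge strongly, and are multiplied by compact operators. ∎

Call *profile* a real sequence $k$ with $k(-\infty)=0$ and with a finite limit $k(+\infty)$.

**Lemma 2.2.** *If $k$ is a profile, the eigenvalues of $L[u,k]$ can be labeled in nondecreasing order so that*
$$
\lambda_j-j\to0\quad(j\to-\infty),\qquad \lambda_j-j\to k(+\infty)M\quad(j\to+\infty).
$$
*For $u$ in a compact set and $k$ in a segment of profiles, these limits are uniform and each $\lambda_j$ is continuous. Each $\lambda_j$ is nondecreasing in $k$. The unit eigenfunctions satisfy $\operatorname{dist}(f_j,\mathbb Ce_j)\to0$ as $j\to-\infty$.*

*Proof.* By (2.1) and Lemma 2.1, $S^{-j}L[u,k]S^j-j$ converges in the norm resolvent sense, with the stated uniformity. The limit is $D$ as $j\to-\infty$, and $D+k(+\infty)|u|^2$ as $j\to+\infty$. These operators have simple spectra $\mathbb Z$ and $\mathbb Z+k(+\infty)M$.

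This gives the labeling, the continuity, the claim on $f_j$, and the second limit up to an additive integer. That integer is constant along the segment from $0$ to $k$, so it vanishes. Monotonicity follows from first order perturbation theory when $u$ is bounded, and by continuity in general. ∎

Since $F(\cdot+1)\ge F$, this lemma and (2.1) show that
$$
\sigma(\lambda_j(u)-j)\ \text{ is nondecreasing in } j,\text{ with limits } 0 \text{ and } M(u). \tag{2.3}
$$
In particular the spectrum of $L_u$ determines the mass, and it is simple for $u\in\mathcal X$.

The next lemma controls the two functions that also appear in the gauge approach of [CFL26a].

**Lemma 2.3.** *Let $\tilde u=e^{i\sigma\theta}u$. With $C$ depending only on an upper bound for $M$,*
$$
\sum_{n\le j}|\widehat u(n)|^2\le C|\lambda_j(u)-j|,\qquad \sum_{n>j}|\widehat{\tilde u}(n)|^2\le C|\lambda_j(u)-j-\sigma M| .
$$

*Proof.* By continuity we may assume that $u$ is bounded. Put $h=F(D)^{1/2}(\bar ue_j)$, so that
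$$
\|h\|^2=\sum_nF(j-n)|\widehat u(n)|^2\le M.
$$
We claim that $\|h\|^2\le C|\lambda_j(u)-j|$. We may assume $|\lambda_j(u)-j|\le\frac12$.

For $0<\tau\le1$, let $\lambda$ be the $j$-th eigenvalue of $L[u,\tau\sigma F]$, with eigenfunction $f$. By monotonicity, $|\lambda-j|\le|\lambda_j(u)-j|$. Let $G$ be the inverse of $D-\lambda$ on $e_j^\perp$, extended by $Ge_j=0$. Its kernel is bounded by an absolute constant $C_0$. So the self-adjoint operator $A=F(D)^{1/2}\bar uGuF(D)^{1/2}$ has norm at most $C_0M$. Choose $\tau=(1+2C_0M)^{-1}$.

With $\alpha=\langle f|e_j\rangle$ and $p=F(D)^{1/2}(\bar uf)$, the eigenvalue equation reads
$$
f=\alpha e_j-\tau\sigma GuF(D)^{1/2}p,\qquad(\lambda-j)\alpha=\tau\sigma\langle p|h\rangle .
$$
Thus $(1+\tau\sigma A)p=\alpha h$, and $\alpha\ne0$. Therefore
$$
|\lambda-j|=\tau\langle(1+\tau\sigma A)^{-1}h|h\rangle\ge\tfrac23\tau\|h\|^2 .
$$
This proves the claim. The first inequality follows since $F\ge\frac12$ on $\mathbb Z_{\ge0}$.

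By (2.1) and the reflection $x\mapsto-x$, the operator $\sigma M-L_u$ is unitarily equivalent to $L[\tilde u(-\cdot),\sigma(1-F(-\cdot))]$. Its eigenvalue of index $-j$ is $\sigma M-\lambda_j(u)$. The same argument applied to this operator gives the second inequality. ∎

**Remark 2.1.** Let $\delta=\infty$ and $u\in L^2_+\cap\mathcal X$. Then $L_ue_j=je_j$ for $j<0$. If $\sigma=1$, $L_u\ge0$ on $L^2_+$. If $\sigma=-1$, $j-1<\lambda_j\le j$ by (2.3). In both cases $\lambda_j=j$ for all $j<0$. Conversely, this property implies $u\in L^2_+$ by Lemma 2.3.

**Proposition 2.4.** *Let $\mathcal K\subset\mathcal X$ be compact. The set $\operatorname{Iso}(\mathcal K)$ of all $u$ such that $L_u$ has the same spectrum as some $L_{u'}$, $u'\in\mathcal K$, is compact in $\mathcal X$.*

*Proof.* The set is closed by Lemma 2.2. Let $(u_n)$ be a sequence in it, and write $M_n,\theta_n,\tilde u_n$ for the associated quantities. By Lemmas 2.2 and 2.3, the sequences $(1-\Pi)u_n$ and $\Pi\tilde u_n$ are relatively compact in $L^2$.

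Passing to a subsequence, we may assume that $|u_n|^2dx/2\pi$ converges weakly to a measure $\nu$. By Helly's theorem, we may also assume that $\theta_n\to\theta$ pointwise. The jump of $\theta$ at $x$ is $2\pi\nu(\{x\})$. Put $g_n=e^{-i\sigma\theta_n}$ and $g=e^{-i\sigma\theta}$.

**Step 1. The atoms of $\nu$ are integers.** We have
$$
g_n'=-i\sigma\,u_n\overline{\tilde u_n}+i\sigma M_ng_n .
$$
The function $\Pi u_n\cdot\overline{(1-\Pi)\tilde u_n}$ is bounded in $L^1$ and has only positive frequencies. The other terms of $u_n\overline{\tilde u_n}$ contain a factor that is relatively compact in $L^2$, so they are equi-integrable.

Hence $g_n=A_n+C_n$, where $A_n$ is bounded in the disc algebra and $C_n$ is bounded and equicontinuous. We may assume $C_n\to C$ uniformly. Then $A=g-C$ has bounded variation and no negative frequency. By the F. and M. Riesz theorem, it agrees almost everywhere with a continuous function. So $g$ has no jumps, which proves the claim. From now on $g$ and $A$ denote the continuous representatives.

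**Step 2. There are no atoms.** If $\sigma=-1$, this follows from $\nu(\mathbb T)<1$. Let $\sigma=1$, and let $p$ be the total mass of the atoms. The continuous part of $\theta$ has increment $-2\pi p$ over a period, so $g$ has winding number $p$. Therefore $g_n\bar g$ has winding number $-p$. On the other hand,
$$
g_n\bar g=1+\bar g(A_n-A)+o(1)\quad\text{in }L^\infty .
$$
The Fourier coefficients of $A_n-A$ tend to $0$. Approximating $\bar g$ by trigonometric polynomials, we see that the distance from $g_n\bar g$ to the disc algebra tends to $0$. Since $|g_n\bar g|=1$, the argument principle gives $-p\ge0$. So $p=0$.

**Step 3.** As $\nu$ has no atoms, $g_n\to g$ uniformly. Finally,
$$
\Pi u_n=\Pi g_n\Pi\tilde u_n+\Pi g_n(1-\Pi)\tilde u_n
$$
is relatively compact, because the Hankel operator $\Pi g(1-\Pi)$ is compact. ∎

## 3. The flow on $L^2$

### 3.1. A Lax pair with spectral parameter

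For $\delta<\infty$, set $\ell=\pi/(2\delta)$ and
$$
K(\xi)=\frac1{1-e^{-2\delta\xi}},\qquad K^\circ(\xi)=K(\xi)-\tfrac12=\tfrac12\coth(\delta\xi).
$$
These functions are $2i\ell$-periodic. They satisfy the equivalent identities
$$
\begin{aligned}
K(a)K(b)&=K(a-b)K(b)+K(b-a)K(a),\\
K^\circ(a)K^\circ(b)&=\tfrac14+K^\circ(a-b)\big(K^\circ(b)-K^\circ(a)\big).
\end{aligned}\tag{3.1}
$$
Define
$$
L_\kappa=D+\sigma uK(D+\kappa)\bar u,\qquad P_\kappa=D^2+2\sigma uDK(D+\kappa)\bar u .
$$
The family $P_\kappa$ has no pole in $|\operatorname{Re}\kappa|<1$, and (INLS) reads $i\partial_tu=P_0u$. Both operators are self-adjoint on the line $\Lambda=\{\operatorname{Im}\kappa=\ell\}$, and $L_u=L_{\kappa_*}$ for $\kappa_*=\frac12+i\ell$.

**Convention.** For $\delta=\infty$, all operators depending on $\kappa$ are understood to be constant in $\kappa$, with $L_\kappa=L_u$ and $P_\kappa=D^2+2\sigma uD\Pi\bar u$. The complex analysis below is then unnecessary. The identities (3.1) hold for $K=\mathbf 1_{(0,\infty)}$ at nonzero real arguments.

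**Lemma 3.1.** *Along a regular solution,*
$$
i\partial_tL_\kappa=[P_\kappa,L_\kappa],\qquad S^{-1}P_{\kappa-1}S=P_\kappa+2L_\kappa+1 .
$$

*Proof.* The second identity follows from $S^{-1}DS=D+1$. For the first, take $\kappa=\frac12$ if $\delta=\infty$. Write $K=K(D+\kappa)$, $G=(D+\kappa)K$ and $V=\frac12(D+\mathcal T)\rho$. In Fourier variables one checks
$$
[(D+\kappa)^2,uK\bar u]+2[uG\bar u,D]=(D^2u)K\bar u-uK(D^2\bar u),
$$
$$
G\rho K-K\rho G=VK-K\bar V .
$$
The last identity is the first line of (3.1) multiplied by $a-b$, and its diagonal entries vanish on both sides. Since $P_\kappa+2\kappa L_\kappa+\kappa^2=(D+\kappa)^2+2\sigma uG\bar u$, we obtain
$$
[P_\kappa,L_\kappa]=\sigma(D^2u+2\sigma Vu)K\bar u-\sigma uK\,\overline{(D^2u+2\sigma Vu)}=i\partial_tL_\kappa .\qquad∎
$$

### 3.2. Spectral characterization of the solution

Let $\mathbb A=\{|\operatorname{Re}\kappa|<\frac34\}$ and $\mathbb B=\{\frac14<\operatorname{Re}\kappa<\frac34\}$.

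**Definition 3.2.** A *dressing* from $u$ to $u'$, with *jump* $J$, is a bounded, holomorphic, $2i\ell$-periodic map $U$ from $\mathbb A$ to the bounded operators on $L^2$ such that

* (a) $U(\bar\kappa)^*=U(\kappa)^{-1}$;
* (b) $U(\kappa)L_\kappa(u)=L_\kappa(u')U(\kappa)$ on $\mathbb A\cap\Lambda$;
* (c) $S^{-1}U(\kappa-1)S=U(\kappa)J(\kappa)$ on $\mathbb B$.

By (a) and periodicity, $U$ is unitary on $\Lambda$. Hence $L_u$ and $L_{u'}$ have the same spectrum. Also $J(\kappa)^{-1}=J(\bar\kappa)^*$.

**Proposition 3.3 (Uniqueness).** *Let $U_1,U_2$ be dressings from $u$ to $u_1',u_2'$ with the same jump. Then $U_1=cU_2$ and $u_1'=c'u_2'$ for unimodular constants $c,c'$.*

*Proof.* The function $Z=U_1U_2^{-1}$ satisfies $Z(\kappa)=S^{-1}Z(\kappa-1)S$ on $\mathbb B$. Since $S$ is unitary, this relation extends $Z$ to a bounded entire function. So $Z$ is a constant unitary operator commuting with $S$.

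By (b) and (2.1), $Z$ intertwines $L[u_2',\sigma F(\cdot+j)]$ and $L[u_1',\sigma F(\cdot+j)]$ for every $j$. Letting $j\to-\infty$, we see that $Z$ commutes with $D$. As it also commutes with $S$, it is a scalar.

The two families of operators therefore coincide. Subtracting the cases $j=1$ and $j=0$, we find that the kernels $u_i'(x)\overline{u_i'(y)}\varphi(x-y)$ agree for $i=1,2$. Here $\varphi=\sum_n(F(n+1)-F(n))e_n$ is real analytic and not identically zero. Thus $u_1'\otimes u_1'=u_2'\otimes u_2'$. ∎

**Proposition 3.4 (Stability).** *Let $u_n\to u$ in $\mathcal X$, and let $U_n$ be dressings from $u_n$ to $u_n'$. Assume that their jumps $J_n$ are uniformly bounded, and converge strongly on $\mathbb B\cap\Lambda$ to a function $J$ holomorphic on $\mathbb B$. Then, along a subsequence, $u_n'\to u'$ and $U_n(\kappa)\to U(\kappa)$ strongly for all $\kappa\in\mathbb A$, where $U$ is a dressing from $u$ to $u'$ with jump $J$.*

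*Proof.* By Proposition 2.4, we may assume $u_n'\to u'$.

We first bound $U_n$. Suppose $\|J_n\|\le e^b$, and let $m_n$ be the supremum of $\log\|U_n\|$ on $|\operatorname{Re}\kappa|\le\frac12$. By (c), $\log\|U_n\|\le m_n+b$ on $\mathbb A$. This function is subharmonic, and it vanishes on the horizontal sides of the rectangle $\mathbb A\cap\{|\operatorname{Im}\kappa|<\ell\}$. Seen from $|\operatorname{Re}\kappa|\le\frac12$, the vertical sides have harmonic measure at most some $\omega<1$. Thus $m_n\le\omega(m_n+b)$, and $(U_n)$ is uniformly bounded.

By Montel's theorem, a subsequence converges in the weak operator topology to a holomorphic $U$. For $\kappa\in\mathbb A\cap\Lambda$,
$$
U_n(L_\kappa(u_n)-i)^{-1}=(L_\kappa(u_n')-i)^{-1}U_n ,
$$
and the resolvents converge in norm to compact operators. Hence $U_n(\kappa)$ converges strongly on the dense range of $(L_\kappa(u)-i)^{-1}$, and therefore everywhere. The same holds for $U_n(\kappa)^*$. So $U$ is unitary on $\Lambda$ and satisfies (b) and (c) there.

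Properties (a) and (c) follow by analytic continuation. Vitali's theorem gives strong convergence on all of $\mathbb A$. ∎

### 3.3. Regular solutions

Let $u(t)$ be a regular solution with $u_0\in\mathcal X$. Let $U(t,\kappa)$ solve
$$
i\partial_tU=P_\kappa(t)U,\qquad U(0,\kappa)=\mathrm{Id}.
$$
The operators $P_0(t)$ are self-adjoint on $H^2$ and are $C^1$ in $t$ as maps $H^2\to L^2$. So they generate a unitary propagator preserving $H^2$. The difference $P_\kappa-P_0$ is bounded on $L^2$ and on $H^2$, and is holomorphic for $|\operatorname{Re}\kappa|<1$. The Dyson series then defines $U(t,\kappa)$, and (a) holds since $P_{\bar\kappa}^*=P_\kappa$.

By Lemma 3.1, $i\partial_t(L_\kappa-i)^{-1}=[P_\kappa,(L_\kappa-i)^{-1}]$ on $H^2$ for $\kappa\in\Lambda$. This gives (b). Set
$$
J_t(\kappa)=e^{-it(2L_\kappa(u_0)+1)} . \tag{3.2}
$$
Then $S^{-1}U(t,\kappa-1)S$ and $U(t,\kappa)J_t(\kappa)$ are both the propagator of $P_\kappa+2L_\kappa+1$. Therefore **$U(t,\cdot)$ is a dressing from $u_0$ to $u(t)$ with jump $J_t$, and $u(t)=U(t,0)u_0$.**

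In the rest of this section, $L$, $P$ and $U(t)$ denote the values at $\kappa_*$.

*Proof of Theorem 1.1(1).* The spectrum is conserved. Also $\|(L-j)e_j\|=O(|j|^{-4})$ as $j\to-\infty$, so $\lambda_j-j=O(|j|^{-4})$. Hence $\Omega$ is finite and conserved.

We have $i\partial_tu=Pu+Vu$, where $V=\sigma(D+\mathcal T-2DF(D))\rho$. This multiplier decays exponentially, so all derivatives of $V$ are bounded in terms of $M$. Duhamel's formula and (b) give, for $1\le k\le4$,
$$
\|L(t)^ku(t)\|\le\|L(0)^ku_0\|+\Big|\int_0^t\|L(s)^k(Vu)(s)\|\,ds\Big| . \tag{3.3}
$$
By Proposition 2.4, $u(t)$ stays in a compact subset of $L^2$. Thus $\|u\|_\infty^2\le\varepsilon\|u\|_{H^1}+C_\varepsilon$ for every $\varepsilon>0$. Since $\|L-D\|\le\|u\|_\infty^2$, (3.3) and Gronwall's lemma bound $\|u\|_{H^1}$ on bounded time intervals.

For $k\ge2$, we have $\|(L^k-D^k)f\|\le C(\|u\|_{H^{k-1}})\|f\|_{H^{k-1}}$. So (3.3) bounds the $H^k$ norms successively, and the solution is global. ∎

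It remains to fix the constant left free in Proposition 3.3. Put
$$
z_j=e^{-it(2\lambda_j(u_0)+1)},\qquad Z_j=z_jz_{j+1}\cdots z_{-1}\quad(j<0).
$$

**Lemma 3.5.** *As $j\to-\infty$,*
$$
Z_j\langle U(t)e_j|e_j\rangle\longrightarrow e^{-it\Omega(u_0)},
$$
*uniformly for bounded $t$ and for regular $u_0$ in a compact subset $\mathcal K$ of $\mathcal X$.*

*Proof.* For fixed $u_0$, $\|(P(t)-j^2)e_j\|\to0$ locally uniformly in $t$. Hence $U(t)e_j=e^{-itj^2}e_j+o(1)$. Since $Z_j=\exp\big(itj^2-2it\sum_{l=j}^{-1}(\lambda_l-l)\big)$, the limit is as stated. We must prove uniformity.

Let $d=F-F(\cdot-1)\ge0$. For $u\in\operatorname{Iso}(\mathcal K)$, consider the nonnegative trace class operator $\Gamma=(\langle\cdot\rangle d)\star(u\otimes u)$. With $f_j$ the unit eigenfunctions of $L_u$, set
$$
\alpha_j(u)=\langle\Gamma f_j|f_j\rangle+\langle\Gamma Sf_{j-1}|Sf_{j-1}\rangle .
$$
These functions are continuous, and their sum is a constant times $M(u)$. By Dini's theorem, $\sum\alpha_j$ converges uniformly on $\operatorname{Iso}(\mathcal K)$.

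By (2.1), $L-S(L+1)S^{-1}=\sigma d\star(u\otimes u)$. Therefore
$$
|\lambda_l-\lambda_{j-1}-1|\,|\langle Sf_{j-1}|f_l\rangle|\le\sqrt{\alpha_j\alpha_l}.
$$
For $j$ below a uniform threshold and $l\ne j$, the first factor is at least $c|l-j|$. As in [GK21], choose the phases so that $a_j=\langle f_j|Sf_{j-1}\rangle\ge0$. Then
$$
1-a_j\le\|f_j-Sf_{j-1}\|\le C\Big(\alpha_j+\sum_{l\ne j}\frac{\alpha_l}{(l-j)^2}\Big). \tag{3.4}
$$
The right side is uniformly summable. So $S^{-j}f_j$ converges as $j\to-\infty$, and by Lemma 2.2 we may normalize its limit to be $1$. Thus $\|f_j-e_j\|\to0$ uniformly.

Now write $U(t)f_j(0)=b_jf_j(t)$, with $|b_j|=1$. Let $P'$ and $U'$ be the values at $\kappa_*-1$. By (c),
$$
U'(t)Sf_{j-1}(0)=z_{j-1}b_{j-1}Sf_{j-1}(t).
$$
Moreover $P-P'=2\sigma\,(nd(n))\star(u\otimes u)$. Duhamel's formula gives
$$
|b_ja_j(t)-z_{j-1}b_{j-1}a_j(0)|=\big|\langle(U-U')(t)f_j(0)\,|\,Sf_{j-1}(t)\rangle\big|\le\Big|\int_0^t\alpha_j(u(s))\,ds\Big| .
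$$
With (3.4), this shows that $\sum_{j<0}|Z_jb_j-Z_{j-1}b_{j-1}|$ converges uniformly. Since $\langle U(t)e_j|e_j\rangle-b_j\to0$ uniformly, the lemma follows. ∎

*Proof of Theorem 1.1(2) and (3).* Let $u_n\to u_0$ in $\mathcal X$ with $u_n$ regular, and let $t_n\to t$. The maps $e^{it_n\Omega(u_n)}U_n(t_n,\cdot)$ are dressings from $u_n$ to $\Phi_{t_n}(u_n)$. Their jumps are uniformly bounded by (2.2). They converge strongly on $\Lambda$ to (3.2), by Lemma 2.1.

By Proposition 3.4, every subsequence has a further subsequence converging to a dressing $U$ with jump $J_t$. Along it, $\Phi_{t_n}(u_n)\to U(0)u_0$. By the uniformity in Lemma 3.5,
$$
\lim_{j\to-\infty}Z_j\langle U(\kappa_*)e_j|e_j\rangle=1 .
$$
Proposition 3.3 shows that there is only one such $U$. Hence $\Phi_{t_n}(u_n)$ converges to a limit depending only on $(t,u_0)$. This gives the continuous extension. The group law and the conservation of the spectrum pass to the limit. Orbits are relatively compact by Proposition 2.4.

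For (3), Lemma 2.3 and (2.3) give
$$
|\Omega(u_n)|\ge c\sum_{k<0}|k|\,|\widehat u_n(k)|^2 .
$$
Under (1.1), this tends to infinity by Fatou's lemma. The solutions are $e^{-it\Omega(u_n)}\Phi_t(u_n)$, and $\Phi_t(u_n)$ converges locally uniformly in $t$. We conclude by the Riemann–Lebesgue lemma. ∎

## 4. The approximating flows

### 4.1. The gauged equation

Let $u$ be a regular solution and $v=\mathcal G(u)$. This is the periodic version of the gauge used in [GL24]. We have
$$
\partial_t\rho=-\partial_x\big(2\operatorname{Im}(\bar uu_x)+\sigma\rho^2\big),\qquad \rho v_x=\big(\tfrac12\rho_x+i\operatorname{Im}(\bar vv_x)\big)v .
$$
Substituting in (INLS), we find
$$
i\partial_tv=D^2v+\sigma(\mathcal T\rho)v+\tfrac14\rho^2v+\sigma MDv+c(t)v,\qquad c(t)\in\mathbb R. \tag{4.1}
$$
With the convention $d\mathcal H[y]=2\operatorname{Re}\langle y|\nabla\mathcal H\rangle$, the first three terms are the gradient of
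$$
\mathcal H(v)=\|Dv\|^2+\frac\sigma2\langle\mathcal T\rho|\rho\rangle+\frac1{12}\int\rho^3 .
$$
Since $(D+\sigma\rho/2)u=e^{-i\sigma\theta/2}(D+\sigma M/2)v$, we also have
$$
E(u)=\mathcal H(v)+\sigma M\langle Dv|v\rangle+\tfrac14M^3 . \tag{4.2}
$$
By (2.1), the gauged Lax operators are
$$
\mathcal L_\kappa(v)=e^{i\sigma\theta/2}L_\kappa(u)e^{-i\sigma\theta/2}=D+\tfrac\sigma2M+\sigma vK^\circ_\kappa\bar v,\qquad K^\circ_\kappa=K^\circ(D+\kappa).
$$

### 4.2. Commuting Hamiltonians

Fix $M_0$ as in Theorem 1.2. For $r>0$ and $\xi=(\lambda+\frac12)/r$, put
$$
\varphi_r(\lambda)=-\frac{r^2}{2(1+\xi^2)^2},\qquad g_r(\lambda)=\varphi_r'(\lambda)=\frac{2r\xi}{(1+\xi^2)^3}.
$$
Then $g_r(\lambda)\to2\lambda+1$ as $r\to\infty$.

Let $M(v)<M_0+1$ and $\frac18\le\operatorname{Re}\zeta\le\frac78$. By (2.2), $\mathcal L_\zeta$ is within bounded distance of the self-adjoint operator $\mathcal L_{\kappa_*}$. So for large $r$, its resolvents $G_\pm$ at $-\frac12\pm ir$ have norm at most $2/r$. Define
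$$
\mathcal F_r(v)=-\sigma\operatorname{Av}_\zeta\operatorname{Tr}\varphi_r(\mathcal L_\zeta(v)),\qquad X_r=-i\nabla\mathcal F_r,\qquad Q_\zeta=g_r(\mathcal L_\zeta).
$$
Here $\operatorname{Av}_\zeta$ is the average over a segment $[s-i\ell,s+i\ell]$ with $\frac18\le s\le\frac78$. It is omitted if $\delta=\infty$. By Cauchy's theorem, $\mathcal F_r$ does not depend on $s$. It is real valued, and real analytic by Lemma 2.1. So $X_r$ is locally Lipschitz in $L^2$.

We can write $Q_\zeta=G_+TG_+$, where $T$ is $G_+^2$ times a bounded operator. The singular value expansion of $T$ gives $Q_\zeta=\sum_if_i\otimes\tilde f_i$ with $\sum\|f_i\|_\infty\|\tilde f_i\|_\infty<\infty$. Hence, for every bounded sequence $a$, the operator $a\star Q_\zeta$ is bounded, and by Lemma 2.1 it depends analytically on $v\in L^2$. If $v$ is bounded, then $G_+$ and $G_+^*$ map $L^2$ to $H^1$ with norm at most $C_r(1+\|v\|_\infty^2)$. In that case
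$$
\sum_i\|f_i\|_{H^1}\|\tilde f_i\|_{H^1}\le C_r(1+\|v\|_\infty)^8 . \tag{4.3}
$$
Differentiating the trace, we obtain
$$
X_r(v)=i\operatorname{Av}_\zeta y_\zeta+ic(v)v,\qquad y_\zeta=\sum_if_i\,\overline{(K^\circ_\zeta)^*(\bar v\tilde f_i)},\qquad c(v)\in\mathbb R. \tag{4.4}
$$
Since $\mathcal F_r$ is real, the conjugate of $\operatorname{Av}y_\zeta$ is $\operatorname{Av}y'_\zeta$, where $y_\zeta'=\sum_i\overline{\tilde f_i}\,K^\circ_\zeta(\bar vf_i)$.

**Proposition 4.1.** *The field $X_r$ generates a global flow $\Psi^r_t$ on $\{M\le M_0\}$. At smooth points, the derivatives of $M$ and $E\circ\mathcal G^{-1}$ along $X_r$ vanish. For all $t$, and all $u$ with $M(u)\le M_0$,*
$$
\inf_{|c|=1}\|\mathcal G^{-1}\Psi^r_t\mathcal G(u)-c\,\Phi_t(u)\|\longrightarrow0\qquad(r\to\infty).
$$

*Proof.* **Step 1. Conservation laws.** The function $\mathcal F_r$ is invariant under phase rotations and translations. So $X_r$ conserves $M$ and $\langle Dv|v\rangle$. The trace defining $\mathcal F_r$ is conserved by (4.1) for $\zeta\in\Lambda$, hence for all $\zeta$ by analyticity. Thus $\operatorname{Im}\langle\nabla\mathcal H|\nabla\mathcal F_r\rangle=0$, which means that $d\mathcal H[X_r]=0$. We conclude by (4.2).

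**Step 2. The Lax equation.** For $\kappa\in\mathbb A$, choose $s$ with $s-1<\operatorname{Re}\kappa<s$, and set
$$
B_\kappa=\operatorname{Av}_\zeta\;K^\circ(\cdot+\kappa-\zeta)\star Q_\zeta .
$$
This family of bounded operators is holomorphic, periodic and bounded on $\mathbb A$, and $B_{\bar\kappa}^*=B_\kappa$. For $\delta=\infty$, use this formula and the following computation with $\kappa=\frac14$ and $\zeta=\frac34$.

Let $v$ be smooth, $f,\tilde f\in H^1$ and $A=K^\circ_{\kappa-\zeta}$. Put $p=K^\circ_\zeta(\bar vf)$ and $\tilde p=(K^\circ_\zeta)^*(\bar v\tilde f)$. The second line of (3.1) gives the operator identities
$$
K^\circ_\kappa\,\bar vf\,A=\tfrac14\bar vf+pA-K^\circ_\kappa p,\qquad
A\,v\overline{\tilde f}\,K^\circ_\kappa=\tfrac14v\overline{\tilde f}+A\overline{\tilde p}-\overline{\tilde p}K^\circ_\kappa .
$$
It follows that
$$
[\mathcal L_\kappa,fA\overline{\tilde f}]=(\mathcal L_\zeta f)A\overline{\tilde f}-fA\,\overline{\mathcal L_\zeta^*\tilde f}+\sigma\big(f\overline{\tilde p}\,K^\circ_\kappa\bar v-vK^\circ_\kappa\,p\overline{\tilde f}\big).
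$$
Sum this over the expansion of $Q_\zeta$. The first two terms add up to $K^\circ(\cdot+\kappa-\zeta)\star[\mathcal L_\zeta,Q_\zeta]=0$. Averaging in $\zeta$ and using (4.4), we get
$$
[B_\kappa,\mathcal L_\kappa]=-\sigma\operatorname{Av}_\zeta\big(y_\zeta K^\circ_\kappa\bar v-vK^\circ_\kappa y'_\zeta\big)=i\,d\mathcal L_\kappa[X_r].
$$
For $\kappa\in\Lambda$, the same identity then holds with $(\mathcal L_\kappa-i)^{-1}$ in place of $\mathcal L_\kappa$. In that form it extends to $v\in L^2$ by continuity. So the flow is isospectral, and it is global by Proposition 2.4.

**Step 3. The jump.** Let $\kappa\in\mathbb B$. Then $S^{-1}B_{\kappa-1}S$ and $B_\kappa$ are averages of the same function of $\zeta$, over $s=\frac18$ and $s=\frac78$ respectively. Modulo $2i\ell$, the only pole between these lines is $\zeta=\kappa$, with residue $-Q_\kappa/(2\delta)$. Hence
$$
S^{-1}B_{\kappa-1}S-B_\kappa=g_r(\mathcal L_\kappa).
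$$
For $\delta=\infty$, this holds because $K^\circ(n+\frac12)-K^\circ(n-\frac12)=\mathbf 1_{n=0}$.

We now argue as in Section 3.3. The propagator of $B_\kappa$, composed with the gauge factors at times $0$ and $t$, is a dressing from $u$ to $\mathcal G^{-1}\Psi^r_t\mathcal G(u)$. Its jump is $e^{-itg_r(L_\kappa(u))}$.

By partial fractions in $\xi$ and the resolvent identity, $\|g_r(L_\kappa)-g_r(L_{\kappa_*})\|\le C$ on $\mathbb B$, uniformly in $r$. So these jumps are uniformly bounded. On $\Lambda$ they converge strongly to (3.2), by the spectral theorem. Propositions 3.4 and 3.3 finish the proof. ∎

### 4.3. The Hardy space

Let $\delta=\infty$, and define the locally Lipschitz field
$$
X_r^+(u)=-iB^+u,\qquad B^+=\mathbf 1_{\{n\ge1\}}\star g_r(L_u).
$$

**Lemma 4.2.** *The field $X^+_r$ is tangent to $L^2_+$. It differs from the pullback of $X_r$ by $\mathcal G$ by a real multiple of $iu$.*

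*Proof.* By density, let $u$ be smooth. Let $f_j$ be the unit eigenfunctions of $L_u$, and put $p_j^+=\Pi(\bar uf_j)$ and $p_j^-=(1-\Pi)(\bar uf_j)$. The definition of $B^+$ and the eigenvalue equation give
$$
B^+u=\sum_jg_r(\lambda_j)f_j\overline{p_j^-},\qquad\partial_x|f_j|^2=2\sigma\operatorname{Im}\big(p_j^+\overline{p_j^-}\big). \tag{4.5}
$$
Suppose $u\in L^2_+$. By Remark 2.1, the terms with $j\ge0$ lie in $L^2_+$, and the terms with $j<0$ equal $g_r(j)u$. This proves tangency.

Let $\chi=\sum_jg_r(\lambda_j)|f_j|^2$. Modulo $i\mathbb Ru$, formula (4.4) gives
$$
e^{-i\sigma\theta/2}X_r=\tfrac i2\chi u-iB^+u .
$$
By (4.5), the induced variation of $\rho$ is $\sigma\partial_x\chi$. The variation of the gauge factor therefore contributes $-\frac i2\chi u$, modulo $i\mathbb Ru$. This cancels the first term. ∎

Consequently $X_r^+$ conserves $M$ and $E$. Its flow is global on $\{M\le M_0\}$, and converges to $\Phi_t$ up to phases.

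## 5. Construction of the Gibbs measures

Write $[f]^2=\sum|n||\widehat f(n)|^2$. The scaling critical part of the potential energy is
$$
V(h)=\frac\sigma2[\,|h|^2]^2+\frac1{12}\int|h|^6\ \ \text{in (F)},\qquad
V(h)=\frac\sigma2\big([\,|h|^2]^2+[h^2]^2\big)+\frac13\int|h|^6\ \ \text{in (H)}.
$$

**Lemma 5.1.** *Let $M_1>0$, with $M_1<1$ if $\sigma=-1$. There are $c\in(0,1)$ and $C$ such that $V(h)\ge-(1-c)\|Dh\|^2-C$ for all $h\in H^1$ with frequencies in $I$ and $M(h)\le M_1$.*

*Proof.* Only $\sigma=-1$ needs an argument. We first treat (F). Let $\rho=|h|^2$, and let $\mathsf H$ be the Hilbert transform, with symbol $-i\operatorname{sgn}n$. As in [GL24], the energy is essentially a square. Indeed $\int\rho(\mathsf H\rho)^2=\frac13(\int\rho^3-M^3)$, so $b=h'+\frac12h\mathsf H\rho$ satisfies
$$
\|b\|^2=\|Dh\|^2+V(h)-\tfrac1{12}M^3,\qquad\|Dh\|^2\le2\|b\|^2+\tfrac16\int\rho^3 .
$$
It suffices to prove that $\int\rho^3\le C(1+\|b\|^2)$.

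Let $f(x,y)=\sum_{n\ge1}\widehat\rho(n)e^{in(x+iy)}$, so that $|f|\le M/y$. Take the positive frequencies of the identity $\rho'+\rho\mathsf H\rho=2\operatorname{Re}(\bar hb)$. This shows that $-i(\partial_yf+f^2+Mf)$ is the holomorphic extension of the positive frequency part of $2\operatorname{Re}(\bar hb)$. By the theorems of M. Riesz and Hardy–Littlewood, the function
$$
m(x)=1+\sup_{y>0}|\partial_yf+f^2|
$$
satisfies
$$
\|m\|_{L^{3/2}}\le C\big(1+\|\rho\|_{L^3}+\|\rho\|_{L^3}^{1/2}\|b\|\big).
$$

We claim that $|f(x,0)|^2\le Cm(x)$. Choose $\eta>0$ with $(1+\eta)M_1<1$. Fix $x$ with $m(x)<\eta|f(x,0)|^2$, the other case being trivial. Let $y_1$ be the first $y$ at which $m(x)=\eta|f(x,y)|^2$. On $[0,y_1]$, the function $g=1/f(x,\cdot)$ satisfies $|g'|\le1+\eta$. Since $y_1\le M_1|g(y_1)|$,
$$
|g(y_1)|\le|g(0)|+(1+\eta)M_1|g(y_1)| .
$$
So $|f(x,0)|\le C|f(x,y_1)|$, and the claim follows.

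As $\rho=M+2\operatorname{Re}f(\cdot,0)$, we obtain $\|\rho\|_{L^3}^2\le C\|m\|_{L^{3/2}}$. This implies the required bound.

In (H), we have $\|Dh\|^2+V(h)=E(h)$. By (4.2) and the case (F), $E(h)\ge c\|D\mathcal G(h)\|^2-C$. Finally, $\|Dh\|\le C(1+\|D\mathcal G(h)\|)$ by the Gagliardo–Nirenberg inequality. ∎

*Proof of Theorem 1.2(1).* Put $\Delta f=f(x+y)-f(x)$, and let $d\varpi=dy/(8\pi\sin^2\frac y2)$ on $(-\pi,\pi)$. Then
$$
[f]^2=\iint|\Delta f|^2\,d\varpi .
$$

**Step 1. Random objects.** Let $Y$ have law $W$, and set
$$
A_N=\int|\Delta Y_N|^2d\varpi-c_N,\qquad A_N'=\int(\Delta Y_N)^2d\varpi .
$$
We have
$$
\int(e^{iny}-1)(e^{-in'y}-1)\,d\varpi=\tfrac12(|n|+|n'|-|n-n'|)\in[0,\min(|n|,|n'|)] .
$$
So the $k$-th Fourier coefficients of $A_N$ and $A_N'$ are partial sums of centered second order Gaussian series, with variance at most
$$
C\sum_n\max(\langle n\rangle,\langle n-k\rangle)^{-2}\le C\langle k\rangle^{-1}.
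$$
Hence $A_N$ and $A_N'$ converge in $L^2(W;H^{-1/4})$.

It is standard that $Y_N$ converges in probability in the Hölder space $C^{2/5}$. In (F), $\langle DY_N|Y_N\rangle$ is centered by symmetry, and it converges in $L^2(W)$.

**Step 2. A deterministic estimate.** Let $Y$ and $h$ be trigonometric polynomials of degree at most $N$ with frequencies in $I$, and let $w=Y+h$. Assume that $\|h\|\le C_0$ and
$$
\|Y\|_{C^{2/5}}+\|A_N(Y)\|_{H^{-1/4}}+\|A'_N(Y)\|_{H^{-1/4}}\le C_0,\qquad\text{and, in (F),}\quad|\langle DY|Y\rangle|\le C_0. \tag{5.1}
$$
With $H=1+\|h\|_{H^1}$, we claim that
$$
|R_N(w)-V(h)|\le CH^{11/6}, \tag{5.2}
$$
where $C$ does not depend on $N$.

Write $\Delta|w|^2=a_1+a_2+a_3$, where $a_1=\Delta|h|^2$ and $a_2=2\operatorname{Re}(\bar w\Delta Y)$. Then
$$
|a_1|\le(|h|+|h(\cdot+y)|)|\Delta h|,\qquad|a_2|\le C|w||y|^{2/5},\qquad|a_3|\le C(|\Delta h|+|y|^{4/5}).
$$
We use $\|h\|_\infty\le CH^{1/2}$ and $\|\Delta h\|\le C(H|y|)^{2/3}$. For each $y$, they give
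$$
\int\big(|a_1a_2|+|a_1a_3|+|a_2a_3|+a_3^2\big)\le CH^{11/6}|y|^{16/15},
$$
which is integrable against $d\varpi$. Therefore
$$
[\,|w|^2]^2-2c_NM(w)=[\,|h|^2]^2+2\int|w|^2A_N+2\operatorname{Re}\int\bar w^2A'_N+O(H^{11/6}). \tag{5.3}
$$
The same argument with $a_1=\Delta(h^2)$ and $a_2=2w\Delta Y$ gives
$$
[w^2]^2-4c_NM(w)=[h^2]^2+4\int|w|^2A_N+O(H^{11/6}). \tag{5.4}
$$
The pairings with $A_N$ and $A_N'$ are bounded by $C\|w\|_\infty\|w\|_{H^{1/4}}\le CH^{3/4}$.

For the remaining terms, $\int(|w|^6-|h|^6)=O(H^{3/2})$, and $\langle Dw|w\rangle=O(H)$ in (F). The symbol of $\mathcal T-|D|$ is summable, so its contribution is $O(1)$. This proves (5.2).

When $h=0$, the error terms in (5.3) and (5.4) are continuous functions of $Y\in C^{2/5}$, independent of $N$. By Step 1, $R_N$ therefore converges in probability. Since $M(w_N)$ increases to $M(w)$, we also get $\varrho_N\to\varrho$ in probability.

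**Step 3. Uniform integrability.** Choose $\eta>0$ such that $M_1=(\sqrt{M_0}+\eta)^2$ is allowed in Lemma 5.1. Let $\mathcal A_N$ be the closed set of polynomials $Y$ satisfying $\|Y\|\le\eta$ and (5.1). Since $W(\|Y\|\le\eta)>0$, Step 1 shows that for large $C_0$ the probability of $\{w_N\in\mathcal A_N\}$ is bounded below, uniformly in $N$.

Let $d_N$ be the distance from $w_N$ to $\mathcal A_N$ for the norm $\|h\|_{H^1}^2=\|h\|^2+\|Dh\|^2$. The Gaussian isoperimetric inequality [Bo75] gives $W(d_N>s)\le e^{-\beta(s-s_0)^2}$ for $s\ge s_0$, with $s_0$ independent of $N$.

If $M(w_N)\le M_0$, write $w_N=Y+h$ with $Y\in\mathcal A_N$ and $\|h\|_{H^1}=d_N$. Then $M(h)\le M_1$. By (5.2) and Lemma 5.1,
$$
-R_N\le(1-c/2)\,d_N^2+C .
$$
Thus
$$
\sup_N\|\varrho_N\|_{L^p(W)}<\infty\quad\text{for some }p>1, \tag{5.5}
$$
and $\varrho_N\to\varrho$ in $L^1(W)$. Finally $\int\varrho\,dW>0$, since $R$ is finite and $W(M\le M_0)>0$. ∎

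## 6. Invariance of the Gibbs measures

Fix a large $r$. Let $X=X_r$ in (F) and $X=X_r^+$ in (H), and let $\Psi_t$ be its flow. We consider the field $\pi_NX$ on the space of trigonometric polynomials $w$ of degree at most $N$ with frequencies in $I$. For such $w$, put
$$
\Theta=\Big(2+\max_{|n|\le N}\langle n\rangle|\widehat w(n)|\Big)\log(N+2).
$$
We write $A\lesssim B$ for $A\le C\Theta^CB$, with $C$ independent of $N$ and $w$. Thus
$$
\|\widehat w\|_{\ell^1}+\|w\|_{H^{1/2}}\lesssim1,\qquad\|w\|_{H^1}\lesssim N^{1/2}. \tag{6.1}
$$

**Lemma 6.1.** *If $M(w)\le M_0$, then $dM[\pi_NX]=0$ and $|d\mathcal E[\pi_NX]|\lesssim N^{-1/2}$.*

*Proof.* We know that $dM[X]=d\mathcal E[X]=0$. The first claim follows, and
$$
d\mathcal E[\pi_NX]=-2\operatorname{Re}\langle(1-\pi_N)X\,|\,(1-\pi_N)\nabla\mathcal E\rangle .
$$
The projector $1-\pi_N$ removes $D^2w$. The other terms of $\nabla\mathcal E$ that survive contain at most one derivative. By (6.1), $\|(1-\pi_N)\nabla\mathcal E\|\lesssim N^{1/2}$. It remains to prove that $\|(1-\pi_N)X\|\lesssim N^{-1}$.

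By (4.3), (4.4) and the same expansion for $g_r(L_u)$, it suffices to treat $f\,a(D)(w\overline{\tilde f})$ with $\|f\|_{H^1}=\|\tilde f\|_{H^1}=1$ and $|a|\le1$. Its Fourier coefficients are bounded by $\alpha*|\widehat w|$, where $\alpha\ge0$ and $\sum\langle k\rangle^2\alpha_k^2\le C$.

If $|k|\le N/2$, the translate of $\widehat w$ by $k$ has at most $|k|$ nonzero entries outside $[-N,N]$, each of size $\lesssim N^{-1}$. These $k$ contribute
$$
\lesssim N^{-1}\sum_{|k|\le N/2}|k|^{1/2}\alpha_k\lesssim N^{-1}.
$$
The other $k$ contribute at most $\|\alpha\mathbf 1_{|k|>N/2}\|_{\ell^2}\|\widehat w\|_{\ell^1}\lesssim N^{-1}$. ∎

**Lemma 6.2.** *If $M(w)\le M_0$, then $|\operatorname{div}\pi_NX|\lesssim N^{-1/2}$.*

*Proof.* In (F), the field $\pi_NX$ is Hamiltonian, so its divergence vanishes.

In (H), we use the notation of (4.5), with indices $j,l\ge0$. The divergence is twice the real part of the trace of the complex linear part of the differential. The term $-i\pi_NB^+\pi_N$ contributes nothing, since $B^+$ is self-adjoint.

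It remains to differentiate $g_r(L_w)$. The complex linear part of its variation in the direction $y$ has matrix entries $\sigma g_{jl}\langle yp_l^+|f_j\rangle$. Here $g_{jl}$ is the divided difference of $g_r$ at $(\lambda_j,\lambda_l)$. Summing over $y=e_0,\dots,e_N$ gives
$$
\operatorname{div}\pi_NX=\sum_{j,l\ge0}g_{jl}\,t^N_{jl},\qquad t^N_{jl}=2\sigma\operatorname{Im}\big\langle\pi_N(f_j\overline{p_l^-})\,\big|\,f_j\overline{p_l^+}\big\rangle .
$$
By (2.3),
$$
g_{jl}=g_{lj},\qquad|g_{jl}|\le C\big(\langle j\rangle^{-5}+\langle l\rangle^{-5}\big)\langle j-l\rangle^{-1}.
$$

The norm $\|f\|_*=\|f\|_{H^{1/2}}+\|\widehat f\|_{\ell^1}$ is an algebra norm, and bounded Fourier multipliers act boundedly on it. Since $\|(D-j)f_j\|\lesssim1$, we have
$$
\|S^{-j}f_j\|_*+\|S^{-l}p_l^\pm\|_*\lesssim1,\qquad\text{and hence}\qquad\|p_l^-\|\lesssim\langle l\rangle^{-1/2}. \tag{6.2}
$$
Let $t_{jl}$ be defined like $t^N_{jl}$, without $\pi_N$. By (4.5),
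$$
t_{jl}=\int|f_j|^2\,\partial_x|f_l|^2=-t_{lj}.
$$
By (6.2) and this antisymmetry, $|t_{jl}|\lesssim\langle\max(j,l)\rangle^{-1/2}$. So $\sum g_{jl}t_{jl}$ converges absolutely, and its sum is zero.

By (6.2), the two functions $S^{l-j}f_j\overline{p_l^\pm}$ have $H^{1/2}$ norm $\lesssim1$. Also $f_j\overline{p_l^-}\in L^2_+$. Therefore
$$
|t^N_{jl}-\mathbf 1_{\{j-l\le N\}}t_{jl}|\lesssim\langle N-j+l\rangle^{-1}.
$$
Writing $k=j-l$, we conclude that
$$
|\operatorname{div}\pi_NX|\lesssim\sum_{k>N}k^{-3/2}+\sum_k\langle k\rangle^{-1}\langle N-k\rangle^{-1}\lesssim N^{-1/2}.\qquad∎
$$

*Proof of Theorem 1.2(2).* Let $\Psi^N_t$ be the flow of $\pi_NX$. It conserves the mass, so it is global on $\{M\le M_0\}$. Under $\varrho_N\,dW$, the variable $w_N$ has a Lebesgue density proportional to
$$
\mathbf 1_{\{M\le M_0\}}\exp\big(-\beta\mathcal E-\beta(1-q\sigma c_N)M\big).
$$
For bounded continuous $f$ on $L^2$, Liouville's formula gives
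$$
\Big|\int\big(f(\Psi_t^Nw_N)-f(w_N)\big)\varrho_N\,dW\Big|\le|t|\,\|f\|_\infty\int\big(|\operatorname{div}\pi_NX|+\beta|d\mathcal E[\pi_NX]|\big)\varrho_N\,dW .
$$
Every moment of $\Theta$ under $W$ is bounded by a power of $\log N$. By Lemmas 6.1 and 6.2, (5.5) and Hölder's inequality, the right side tends to $0$.

Since $X$ is locally Lipschitz and $\Psi_t$ is global, Gronwall's lemma gives $\Psi^N_tw_N\to\Psi_tw$ whenever $M(w)\le M_0$. As $\varrho_N\to\varrho$ in $L^1(W)$, the flow $\Psi_t$ preserves $\varrho\,dW$.

Now let $r\to\infty$. By Proposition 4.1, Lemma 4.2 and dominated convergence,
$$
\int f\circ\Phi_t\,d\mu=\int f\,d\mu
$$
for every bounded continuous $f$ that is invariant under phase rotations. These rotations preserve $\mu$ and commute with $\Phi_t$. Averaging a general $f$ over them, we obtain $(\Phi_t)_*\mu=\mu$. ∎

*Proof of Theorem 1.2(3).* The statement for (H) is Remark 2.1.

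In (F), we have $w=gu$ with $g=e^{i\sigma\theta/2}\in H^1$. Multiplication by $g$ preserves $H^{1/2}$, and the Hankel operator $(1-\Pi)g\Pi$ maps $L^2$ into $H^{1/2}$. So if (1.1) fails for $u$, then $(1-\Pi)w\in H^{1/2}$. This has $W$-probability zero, because $\sum_{n<0}|\gamma_n|^2/|n|$ diverges almost surely. ∎

## 7. Open problems

1. In the focusing case with $M_0\ge1$, is the Gibbs measure still finite, and is almost every solution global? Lemma 5.1 and Proposition 2.4 both use that the mass is less than $1$.

2. Is the mass threshold of Theorem 1.1 sharp at finite depth?

3. The model in [CFL26a] allows an additional term $\gamma|u|^2u$. Our Lax pair requires $\gamma=0$, and we do not treat the Gibbs dynamics for $\gamma\neq0$.
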